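\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Order by disorder at weak coupling]{Order by disorder at weak coupling\\ in two-dimensional spin systems with $O(n)$ symmetry}
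\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the square-lattice antiferromagnet with $n$-component spins, next-nearest neighbor coupling $J$ and nearest neighbor coupling $\gamma J$. For every $n\ge2$ and $0<\gamma<2$ we prove that, at low temperatures, each ergodic Gibbs state distinguishes rows from columns. As $\gamma\downarrow0$ this happens as soon as $\beta J\ge(\frac{n-1}{2\pi}+o(1))\log(1/\gamma)$, on the logarithmic scale predicted by Chandra, Coleman and Larkin. For $n=3,4$ we also prove that the order is absent when $1/\gamma$ exceeds the correlation length of the sublattices by a logarithmic factor. With a recently announced bound on that length, this shows for $n=4$ that the logarithm cannot be improved. The main tool is a form of Gaussian domination in which the external field depends on the spins.
\end{abstract}

\maketitle

\section{Introduction}

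\subsection{Background}
A two-dimensional spin system with short-range forces keeps its continuous internal symmetries at all positive temperatures \cite{MW,ISV}. Lattice symmetries have no such protection. The standard illustration is the square-lattice antiferromagnet with a dominant next-nearest neighbor coupling. Henley \cite{Henley} argued that thermal fluctuations make this system choose between rows and columns. Chandra, Coleman and Larkin \cite{CCL} predicted that the choice is made at an Ising transition even for Heisenberg spins, whose magnetic order has finite range. They also predicted that the transition temperature vanishes only logarithmically when the nearest neighbor coupling is switched off. The transition has been observed in simulations \cite{Weber}.

Biskup, Chayes and Kivelson \cite{BCK} gave the first proof. For two-component spins and a fixed ratio of the couplings, they constructed two Gibbs states at all sufficiently low temperatures, and they anticipated that the result would extend to more components. Biskup and Koteck\'y \cite[Theorem~4.3]{BK} later showed that, in the same regime, every ergodic Gibbs state is of one of the two types. Neither paper locates the transition, and we know of no later rigorous work that does.

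\subsection{Foreground}
Let $n\ge2$ and place a unit vector $S_r\in\R^n$ at each $r\in\Z^2$. The formal Hamiltonian is
\begin{equation}\label{Ham}
\mathscr H=J\sum_r\bigl(S_r\cdot S_{r+\hat e_x+\hat e_y}+S_r\cdot S_{r+\hat e_x-\hat e_y}\bigr)
+J\gamma\sum_r\bigl(S_r\cdot S_{r+\hat e_x}+S_r\cdot S_{r+\hat e_y}\bigr),
\end{equation}
with $J>0$ and $0<\gamma<2$. In a ground state each of the two sublattices is N\'eel ordered, and the two N\'eel vectors are arbitrary. Fluctuations prefer them to be parallel or antiparallel. These two possibilities are told apart by the sign of the nematic order parameter
\begin{equation}
\fn_r=S_r\cdot(S_{r+\hat e_x}-S_{r+\hat e_y}).
\end{equation}

For small $\gamma$ the preference is worth about $\gamma^2$ per site, so it becomes effective on the length scale $1/\gamma$. It should produce order if and only if the sublattices are still magnetically ordered on that scale. Their correlation length is expected to be $\exp\{(\frac{2\pi}{n-2}+o(1))\beta J\}$ \cite{Polyakov}. The resulting prediction for the transition point is
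\begin{equation}\label{pred}
\beta_{\rm c}J=\Bigl(\frac{n-2}{2\pi}+o(1)\Bigr)\log\frac1\gamma,\qquad\gamma\downarrow0.
\end{equation}
We prove that order sets in no later than \eqref{pred} with $n-1$ in place of $n-2$. For $n=4$, granting a recent bound on the correlation length, we prove that it sets in no earlier than \eqref{pred}. The gap between the two constants remains open.

\subsection{Order by disorder at weak coupling}
Selection of ground states by their fluctuations goes back to \cite{Villain,Shender}. The proof in \cite{BCK} evaluates the free energy of these fluctuations in the harmonic approximation. The errors of that approximation are powers of $1/\beta$ and have to be smaller than $\gamma^2$, so the method requires $\beta$ to exceed a power of $1/\gamma$. In the regime \eqref{pred} the effect to be detected is exponentially small in $\beta$, and the spins in a region of size $1/\gamma$ are far from any single ground state.

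We therefore expand around the \emph{exact} Gibbs measure at $\gamma=0$, which consists of two independent ferromagnets. Their free energy is needed only roughly, because it cancels from the decisive comparison. In addition, they admit infrared bounds, which are not available for \eqref{Ham} itself.

Several ingredients have precedents. The chessboard and contour scheme, and the treatment of fixed $\gamma$, follow \cite{BCK}. The passage from the torus to all ergodic states uses the large-deviation idea of \cite{BK}. Contours made of block averages and estimated by infrared bounds were used for anisotropic rotators by Bricmont and Fontaine \cite{BF}. Our Lemma~\ref{GD} extends the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS}, with diffeomorphisms in place of translations. A change of variables related to that of Lemma~\ref{transport} appears in Crawford's work on order induced by random fields \cite{Crawford}. Finally, the doubling argument of Lemma~\ref{doubling} comes from the recent proofs of spectral gaps released by OpenAI; see \cite{Lu} for an account.

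\section{Main results}

\subsection{Phase coexistence}
The a priori measure is the surface measure on the unit sphere, and Gibbs states $\langle-\rangle$ at inverse temperature $\beta$ are defined by the DLR equations \cite{Georgii}. Invariance and ergodicity of Gibbs states refer to the translations of $\Z^2$.

\begin{theorem}\label{main}
For each $n\ge2$ and $\epsilon>0$ there is a $\beta_0<\infty$ with the following property. If $\beta J\ge\beta_0$ and $0<\gamma\le2-(\beta J)^{-1/4}$, then every ergodic Gibbs state of \eqref{Ham} satisfies
\begin{equation}\label{mainbd}
\tfrac12\bigl|\langle\fn_r\rangle\bigr|\ge1-\frac{n-1}{2\pi\beta J}\log\frac2\gamma-\epsilon .
\end{equation}
Whenever the right-hand side is positive, there are two ergodic Gibbs states, related by a $90^\circ$ rotation of the lattice, in which $\langle\fn_r\rangle$ has opposite signs.
\end{theorem}

Note that $\beta_0$ does not depend on $\gamma$. If $\gamma$ is fixed and $\beta\to\infty$, then $|\langle\fn_r\rangle|\to2$. Neighbors are then nearly parallel in one lattice direction and nearly antiparallel in the other, so next-nearest neighbors are nearly antiparallel. For $n=2$ this is Theorem~2.1 of \cite{BCK}. In all cases $\langle S_r\rangle=0$, by the Mermin--Wagner theorem.

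The converse involves the nearest neighbor $O(n)$ ferromagnet. We say that $(A,\xi)$, with $A,\xi\ge1$, is a \emph{decay bound at $b$} if
\begin{equation}\label{decay}
\langle\sigma_x\cdot\sigma_y\rangle\le Ae^{-|x-y|_\infty/\xi}
\end{equation}
for the weight $\exp\sum b_{uv}\,\sigma_u\cdot\sigma_v$ on every finite subgraph of $\Z^2$, with free boundary conditions and arbitrary $b_{uv}\in[0,b]$.

\begin{theorem}\label{converse}
There is a $c>0$ with the following property. Let $n\in\{3,4\}$, let $(A,\xi)$ be a decay bound at $\beta J$, and suppose that
\[
\gamma\,\xi\log\bigl(A\xi(2+\beta J)\bigr)\le c .
\]
Then $\langle\fn_r\rangle=0$ in every translation-invariant Gibbs state of \eqref{Ham}.
\end{theorem}

Two recent results supply decay bounds.
\begin{enumerate}
\item[(a)] For $n=3$ a decay bound exists at every $b<\infty$ \cite[Theorem~1.1]{OAI1}; see also \cite{DHY} and \cite[Theorem~1.1]{Pei}.
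\item[(b)] For $n=4$ one can take $A$ to be an absolute constant and $\xi=\exp\{\pi b+C\sqrt{(1+b)\log(2+b)}\}$. This is \cite[Theorem~1.5(ii)]{Pei}, which is derived there from estimates of \cite{OAI2}.
\end{enumerate}
These sources are unrefereed preprints. They enter only in parts (2) and (3) of the next statement.

Call $\beta$ \emph{ordered} if some translation-invariant Gibbs state has $\langle\fn_r\rangle\ne0$. Let $\beta_-(\gamma)$ be the infimum of the ordered values and $\beta_+(\gamma)$ the supremum of the others, so that $\beta_-\le\beta_+$.

\begin{corollary}\label{cor}
As $\gamma\downarrow0$:
\begin{enumerate}
\item[(1)] For every $n\ge2$, we have $\beta_+J\le(\frac{n-1}{2\pi}+o(1))\log(1/\gamma)$.
\item[(2)] For $n=3$, statement {\rm(a)} implies that $\beta_-\to\infty$.
\item[(3)] For $n=4$, statement {\rm(b)} implies that
\[
\frac{2}{2\pi}-o(1)\le\frac{\beta_-J}{\log(1/\gamma)}\le\frac{\beta_+J}{\log(1/\gamma)}\le\frac3{2\pi}+o(1).
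\]
\end{enumerate}
\end{corollary}

The lower constant in (3) is the one predicted by \eqref{pred}. For $n=3$, a decay bound with $A,\xi\le e^{Cb}$ would likewise give a logarithmic lower bound, but we do not know of one. We prove no converse for $n\ge5$. For $n=2$ we expect $\beta_+$ to stay bounded, and we do not prove this either.

\subsection{Outline of the proof}
When $\gamma$ is bounded away from zero, the harmonic approximation suffices. For small $\gamma$, Theorem~\ref{main} rests on three observations.
\begin{enumerate}
\item[(1)] A small, explicit displacement of the spins of one sublattice removes the coupling to first order in $\gamma$. What is left is the biquadratic attraction $c_0\gamma^2(\sigma\cdot\tau)^2$ between neighboring spins $\sigma$ and $\tau$ of the two sublattices, up to an error $o(\gamma^2)$ in the free energy.
\item[(2)] Because of this attraction, on scales slightly larger than $1/\gamma$ the two sublattices have the same matrix $\Sigma$ of second moments.
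\item[(3)] On the same scales the covariance matrix of each sublattice is at most $s(1-\Sigma)$, where $s=\log(1/\gamma)/(2\pi\beta J)$. The classical infrared bound would give only $s$ times the identity.
\end{enumerate}
By linear algebra, (2) and (3) force the scalar product of the two block magnetizations to have modulus at least $1-(n-1)s$. Its sign is an Ising variable, and a Peierls argument orders it.

Section~\ref{sec3} contains the free-energy calculations, Section~\ref{sec4} the contour argument, and Section~\ref{sec5} the converse. From now on $J=1$. Constants $c,C$ depend only on $n$, unless a subscript indicates otherwise.

\section{Spin-wave calculations}\label{sec3}

\subsection{Harmonic approximation}
Put $u_r=(-1)^{r_2}S_r$, and write $\sigma$ and $\tau$ for the restrictions of $u$ to the even and the odd sublattice. Each sublattice is a square lattice whose edges are diagonals of plaquettes. We orient these edges from left to right and write $\nabla_e$ for the increment along $e$. Every plaquette contains one even edge $e$ and one odd edge $e^*$. Up to a constant,
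\begin{equation}\label{Hgrad}
\mathscr H=\sum_e\Bigl\{\tfrac12|\nabla_e\sigma|^2+\tfrac12|\nabla_{e^*}\tau|^2-\tfrac\gamma2\,\nabla_e\sigma\cdot\nabla_{e^*}\tau\Bigr\}.
\end{equation}
Each summand is at least $\frac{2-\gamma}4(|\nabla_e\sigma|^2+|\nabla_{e^*}\tau|^2)$. Moreover, $\fn_r=u_r\cdot(u_{r+\hat e_x}+u_{r+\hat e_y})$.

Let $\T_L$ be the $L\times L$ torus, with $L$ even. Let $\PP_L$ and $Z_L$ be the Gibbs measure and the partition function of \eqref{Hgrad} on $\T_L$, and let $p(\beta,\gamma)=\lim L^{-2}\log Z_L$. For $|t|\le2$ define
\[
D_k(t)=4(1-\cos k_1\cos k_2)+2t(\cos k_1-\cos k_2),\qquad
F(t)=\frac12\int_{[-\pi,\pi]^2}\log D_k(t)\,\frac{dk}{(2\pi)^2}.
\]
We have $D_k(\pm2)=4(1\pm\cos k_1)(1\mp\cos k_2)$, whose logarithm is integrable. Hence $F$ is finite and continuous on $[-2,2]$. It is also even and strictly concave, so it is strictly decreasing in $|t|$. Set
\[
f(t)=\frac{n-1}2\log\frac{2\pi}\beta-(n-2)F(\gamma)-F(\gamma t),\qquad\Delta=\beta^{-7/20}.
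\]
For unit vectors $a,b$, let $Z_L^{a,b}$ be the partition function restricted to configurations with $|\sigma_x-a|\le\Delta$ and $|\tau_y-b|\le\Delta$ at all sites.

\begin{lemma}\label{harm}
As $\beta\to\infty$, uniformly in $\gamma\in[0,2]$ and in $a,b$,
\[
\limsup_{L\to\infty}L^{-2}\log Z_L^{a,b}\le f(a\cdot b)+o(1)\qquad\text{and}\qquad p(\beta,\gamma)\ge f(1)-o(1).
\]
\end{lemma}

\begin{proof}
Choose orthonormal bases $(a_i)$ of $a^\perp$ and $(b_i)$ of $b^\perp$ such that $a_i=b_i$ for $i\le n-2$ and $a_{n-1}\cdot b_{n-1}=a\cdot b$. Let $\vartheta^i$ equal $\sigma\cdot a_i$ on even sites and $\tau\cdot b_i$ on odd sites. On the restricted set, the surface measure is $(1+O(\Delta^2))\,d\vartheta$ at each site, and
\[
\beta\mathscr H=\frac\beta2\sum_{i=1}^{n-1}\sum_kD_k(\gamma\,a_i\cdot b_i)\,|\hat\vartheta^i_k|^2+O(\beta\Delta^3L^2),
\]
where $\hat\vartheta$ is the unitary Fourier transform. Note that $\beta\Delta^3\to0$.

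For the upper bound, replace the restriction by the larger factor $\exp\{\frac12\beta\lambda\sum_r(\Delta^2-|\vartheta_r|^2)\}$, with $\lambda=\beta^{-1/2}$, so that $\beta\lambda\Delta^2\to0$. The Gaussian integral gives $f(a\cdot b)$ with $D_k+\lambda$ in place of $D_k$. By Dini's theorem, this change is uniformly small.

For the lower bound, take $a=b$, restrict to $|\vartheta^i_r|\le\Delta/\sqrt n$, and insert the factor $\exp\{-\frac12\beta\lambda\sum_r|\vartheta_r|^2\}\le1$ with $\lambda=\beta^{-1/4}$. Under the resulting Gaussian measure each $\vartheta_r^i$ has variance at most $1/(\beta\lambda)$. By the inequalities of \v Sid\'ak \cite{Sidak} and Chebyshev, the restriction has probability at least $(1-n/(\beta\lambda\Delta^2))^{(n-1)L^2}$. Since $\beta\lambda\Delta^2\to\infty$, the claim follows.
\end{proof}

At $\gamma=0$ the lower bound is sharp:
\begin{equation}\label{p0}
p(\beta,0)=-\frac{n-1}2\log\beta+\text{const}+o(1),\qquad\beta\to\infty.
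\end{equation}
The matching upper bound is proved in Lemma~\ref{fixed}, using only Lemma~\ref{harm} and chessboard estimates.

\subsection{Weak coupling}
For small $\gamma$ we use a torus that is aligned with the sublattices. For even $M\ge4$, let $\D_M$ be the quotient of $\Z^2$ by the periods $(M,M)$ and $(M,-M)$. Each sublattice of $\D_M$ is an ordinary $M\times M$ torus. For fields on its sites or edges we write
\[
\langle f,g\rangle=M^{-2}\sum f\cdot g,\qquad\|f\|_q^q=M^{-2}\sum|f|^q,\qquad\|f\|=\|f\|_2,
\]
and $\tr=M^{-2}\Tr$ for operators on such fields. The Laplacian $\nabla^*\nabla$ has symbol $|\hat k|^2=\hat k_1^2+\hat k_2^2$, where $\hat k_i=2\sin(k_i/2)$ in the coordinates of the sublattice. Integrals over $k$ are normalized averages over $[-\pi,\pi]^2$.

Let $\mu$ be the Gibbs measure on $\D_M$ at $\gamma=0$. Under $\mu$, the fields $\sigma$ and $\tau$ are independent ferromagnets. Put $(\nabla_*\tau)_e=\nabla_{e^*}\tau$. For a probability measure $\nu$ on configurations, define
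\[
V=\tfrac\beta2\langle\nabla\sigma,\nabla_*\tau\rangle,\qquad I(\nu)=M^{-2}\,\nu\Bigl(\log\frac{d\nu}{d\mu}\Bigr),\qquad\cW(\nu)=\gamma\,\nu(V)-I(\nu).
\]
The Gibbs measure of \eqref{Hgrad} on $\D_M$ is proportional to $e^{\gamma M^2V}\mu$, and it maximizes $\cW$.

In the rest of this section, limits are taken along a sequence of parameters such that
\begin{equation}\label{seq}
\beta\to\infty,\qquad\gamma\to0,\qquad\frac{\log(1/\gamma)}{2\pi\beta}\to s<\infty,\qquad M\ge\beta^2\gamma^{-3}.
\end{equation}
All measures $\nu$ are invariant under the translations that preserve the sublattices. The symbol $\sigma\cdot\tau$ stands for $u_r\cdot u_{r+\hat e_x}$ with $r$ even. We smooth a field $q$ by setting
\[
q^\kappa=\kappa^2(\nabla^*\nabla+\kappa^2)^{-1}q,\qquad\kappa=\gamma\beta^{-1/4}.
\]

\begin{theorem}\label{select}
Let $\tilde\nu$ be measures with $\cW(\tilde\nu)\ge\max\cW-o(\gamma^2)$. Suppose that, in mean square under $\tilde\nu$, the fields $\sigma^\kappa$, $\tau^\kappa$, $(\sigma\sigma^T)^\kappa$ and $(\tau\tau^T)^\kappa$ converge to constants $a$, $b$, $\Sigma_\sigma$ and $\Sigma_\tau$. Then
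\[
\tilde\nu(\sigma\cdot\tau)\to a\cdot b\qquad\text{and}\qquad|a\cdot b|\ge1-(n-1)s.
\]
\end{theorem}

The proof occupies the next two subsections. All estimates for $\sigma$ have counterparts with $\sigma$ and $\tau$ interchanged, which we use without comment.

\subsection{Gaussian domination}
Let $\bar\sigma_e$ be the average of $\sigma$ over the two ends of $e$. Since the spins have unit length, $\bar\sigma_e\cdot\nabla_e\sigma=0$. For a polynomial map $w\colon\R^n\to\R^n$ of degree at most two, let $[w]$ be the Euclidean norm of its coefficients.

\begin{lemma}\label{GD}
There are $c,C>0$ such that, for $\beta\ge1$ and any such maps $w_e$,
\begin{equation}\label{GDeq}
\mu\Bigl(\exp\sum_e\Bigl\{\beta\,w_e(\bar\sigma_e)\cdot\nabla_e\sigma-\tfrac\beta2|w_e(\bar\sigma_e)|^2-\mathcal E_e\Bigr\}\Bigr)\le1,
\end{equation}
where $\mathcal E_e=C[w_e]^2\bigl(1+\beta\,\mathbf 1_{\{[w_e]\ge c\}}\bigr)$. If all $w_e$ are constant maps, the terms $\mathcal E_e$ can be omitted.
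\end{lemma}

\begin{proof}
\emph{Step 1: a family of edge weights.} For $z\in\R^n$ let $\psi_z(X)$ be the positive multiple of $e^{-\beta|X-z|^2}$ that has norm one in $L^2(\R^n)$. Let $v\colon\R^n\to\R^n$ be smooth, with $\|Dv\|\le1$. The maps $X\mapsto X\pm\frac12v(X)$ are diffeomorphisms, so the operators
\[
(U_\pm\psi)(X)=\psi\bigl(X\pm\tfrac12v(X)\bigr)\det\bigl(1\pm\tfrac12Dv(X)\bigr)^{1/2}
\]
are unitary. Put $K_v(z,z')=(U_-\psi_z,U_+\psi_{z'})$. This kernel is positive and satisfies $K_v(z',z)=K_{-v}(z,z')$. Also $K_0(z,z')=e^{-\beta|z-z'|^2/2}$ is the edge weight of $\mu$. Expanding the squares gives
\begin{equation}\label{Kv}
\frac{K_v(z,z')}{K_0(z,z')}=\E\Bigl[e^{\beta v(X)\cdot(z'-z)-\frac\beta2|v(X)|^2}\det\bigl(1-\tfrac14Dv(X)^2\bigr)^{1/2}\Bigr],
\end{equation}
where $X$ is Gaussian with mean $\frac12(z+z')$ and covariance $\frac1{4\beta}$ times the identity.

Let $Z(\mathbf v)$ be the partition function of the even sublattice with weight $K_{v_e}$ on each edge $e$. We claim that $Z(\mathbf v)\le Z(\mathbf 0)$. Cut the torus into two halves by a pair of lines that bisect edges. Then $Z(\mathbf v)$ is a scalar product of two vectors in a tensor product of copies of $L^2(\R^n)$, one copy for each cut edge. The norms of these vectors do not depend on the unitaries on the cut edges. Hence $Z(\mathbf v)^2\le Z(\mathbf v')Z(\mathbf v'')$, where $\mathbf v'$ and $\mathbf v''$ vanish on the cut edges and are obtained by reflecting the weights of one half or of the other.

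Among the finitely many assignments with values in $\{0\}\cup\{\pm v_e\}$, take a maximizer of $Z$ with the largest number of zeros. If it had a nonzero entry, a cut through that edge would produce two maximizers, one of them with more zeros. This proves the claim. For constant $w_e$ we take $v_e=w_e$, and \eqref{Kv} gives the last assertion of the lemma.

\emph{Step 2: the choice of $v$.} If $[w_e]\ge c$, the term of $e$ in \eqref{GDeq} is negative once $C$ is large enough, and we take $v_e=0$. We do the same if $w_e=0$. Now let $0<[w]<c$. Put
\[
\tilde w=w-\frac1{8\beta}\sum_i\partial_i^2w,\qquad R=\frac{2c}{[w]}\ge2,\qquad v(X)=\chi(X/R)\,\tilde w(X),
\]
where $0\le\chi\le1$ is a fixed smooth function that equals one on the unit ball and vanishes outside the ball of radius two. Then $\|Dv(X)\|\le C[w](1+|X|)$. Since $v$ vanishes for $|X|\ge2R$, we have $\|Dv\|\le1$ if $c$ is small.

Let $z,z'$ be unit vectors with average $\bar z$. Because $w$ is at most quadratic,
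\[
\E\,\tilde w(X)=w(\bar z),\qquad\E|v(X)|^2\le\E|\tilde w(X)|^2\le|w(\bar z)|^2+C[w]^2/\beta .
\]
On the event $|X|>R$ we have $|X-\bar z|\ge R/2\ge1$, and therefore
\[
|\E\,v(X)-w(\bar z)|\le C[w]R^{-1}\,\E|X-\bar z|^3\le C[w]^2/\beta .
\]
The logarithm of the determinant in \eqref{Kv} has mean at least $-C[w]^2$. Jensen's inequality now gives
\[
\log\frac{K_v(z,z')}{K_0(z,z')}\ge\beta\,w(\bar z)\cdot(z'-z)-\tfrac\beta2|w(\bar z)|^2-C[w]^2 ,
\]
and \eqref{GDeq} follows from Step~1.
\end{proof}

We use the lemma through the entropy inequality $\nu(g)\le\nu(\log\frac{d\nu}{d\mu})+\log\mu(e^g)$. Let $Y$ be an auxiliary random field. Suppose that its conditional law given the spins has, on average under $\nu$, relative entropy $M^2I'$ with respect to some fixed law. If the $w_e$ depend only on $\tau$ and $Y$, then
\begin{equation}\label{master}
M^{-2}\sum_e\E\Bigl\{\beta\,w_e(\bar\sigma_e)\cdot\nabla_e\sigma-\tfrac\beta2|w_e(\bar\sigma_e)|^2-\mathcal E_e\Bigr\}\le I(\nu)+I'.
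\end{equation}

The case of constant maps already gives a rough bound. Apply it first to $\sigma$. Then write the resulting square as an average over a Gaussian field and apply it to $\tau$. For $\gamma<1$ this yields
\begin{equation}\label{rough}
\mu\bigl(e^{2\gamma M^2V}\bigr)\le\mu\bigl(e^{\frac12\beta\gamma^2\sum|\nabla\tau|^2}\bigr)\le(1-\gamma^2)^{-nM^2}.
\end{equation}
Consequently, along \eqref{seq},
\begin{equation}\label{apriori}
\cW(\nu)\le C\gamma^2-\tfrac12I(\nu),\qquad\text{while}\qquad\max\cW\ge\cW(\mu)=0.
\end{equation}

Next comes the infrared bound. Let $P^\sigma$ be the operator on $\R^n$-valued edge fields that acts at $e$ by the matrix $P_e^\sigma=1-\bar\sigma_e\bar\sigma_e^T$.

\begin{lemma}\label{IR}
Let $Q$ be an operator on $\R^n$-valued edge fields, possibly depending on $\tau$, with $0\le Q\le1$. For $0<\theta<1$,
\[
(1-C\theta)\,\beta\,\nu\langle\nabla\sigma,Q\nabla\sigma\rangle\le\nu\bigl(\tr QP^\sigma\bigr)+\frac C\beta\,\nu(\tr Q)+\frac2\theta\,I(\nu).
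\]
\end{lemma}

\begin{proof}
Let $\mathsf X=\beta\,\nu\langle\nabla\sigma,Q\nabla\sigma\rangle$, and let $\zeta$ be an independent standard Gaussian edge field. Take $Y=\zeta+\sqrt{\theta\beta}\,Q^{1/2}\nabla\sigma$. Relative to the law of $\zeta$ we have $I'=\theta\mathsf X/2$. Put
\[
h=\sqrt{\theta/\beta}\,Q^{1/2}Y=h'+h'',\qquad h'=\sqrt{\theta/\beta}\,Q^{1/2}\zeta,\qquad h''=\theta Q\nabla\sigma,
\]
and apply \eqref{master} with $w_e(X)=h_e-(h_e\cdot X)X$. For this choice,
\[
w_e(\bar\sigma_e)\cdot\nabla_e\sigma=h_e\cdot\nabla_e\sigma,\qquad|w_e(\bar\sigma_e)|^2\le h_e\cdot P_e^\sigma h_e .
\]
Since $Q^2\le Q$,
\[
\beta\,\E\langle h,\nabla\sigma\rangle=\theta\mathsf X,\qquad\beta\,\E\langle h,P^\sigma h\rangle\le\theta\,\nu(\tr QP^\sigma)+\theta^2\mathsf X .
\]
Considering separately whether $|h_e'|$ or $|h_e''|$ is the larger, we find $\mathcal E_e\le C(|h'_e|^2+\beta|h'_e|^4+\beta|h''_e|^2)$. Given the spins, $h'_e$ is a centered Gaussian vector with covariance at most $1/\beta$, so $\beta\,\E|h'_e|^4\le C\,\E|h'_e|^2$. Hence
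\[
M^{-2}\sum_e\E\,\mathcal E_e\le C\theta\beta^{-1}\nu(\tr Q)+C\theta^2\mathsf X .
\]
Inserting these estimates into \eqref{master} and dividing by $\theta/2$ gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{select}}
We first show that, at short distances, every measure of small entropy obeys equipartition. Let $\Pi$ be the orthogonal projection onto gradient fields.

\begin{lemma}\label{equi}
Suppose that $I(\nu)\to0$. Then:
\begin{enumerate}
\item[(1)] $\beta\,\nu\|\nabla\sigma\|^2\to n-1$.
\item[(2)] $\beta\,\nu\|\nabla\sigma\|_3^3\to0$.
\item[(3)] If $0\le Q\le\Pi$, where $Q$ may depend on $\tau$, then $\beta\,\nu\langle\nabla\sigma,Q\nabla\sigma\rangle=\nu(\tr QP^\sigma)+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The pressure of one sublattice of $\D_M$ is $p(\beta,0)+O(\beta/M)$. For fixed $\lambda>0$, the law of $\sigma$ has nonnegative relative entropy with respect to the ferromagnet at inverse temperature $\lambda\beta$. Therefore
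\[
\tfrac12(\lambda-1)\,\beta\,\nu\|\nabla\sigma\|^2+p(\lambda\beta,0)-p(\beta,0)+I(\nu)\ge-o(1).
\]
Use \eqref{p0}, and then let $\lambda\to1$ from either side.

(2) Fix $\epsilon>0$ and a component $i$. Let $Y_e$ be the sign of $\nabla_e\sigma^i$ if $|\nabla_e\sigma^i|>\epsilon$, and let $Y_e=0$ otherwise. Put $m=\nu\|Y\|^2$ and $q=e^{-\beta\epsilon^2/4}$. We compare $Y$ with independent variables that take each of the values $\pm1$ with probability $q/2$. For large $\beta$ this gives $I'\le m\log(2/q)+4q$. Now apply \eqref{master} with $w_e$ equal to $\epsilon Y_e$ times the $i$th basis vector. The result is
\[
m\bigl(\tfrac14\beta\epsilon^2-\log2\bigr)\le I(\nu)+4q,
\]
so $\beta m\to0$. Together with (1), this yields $\limsup\beta\,\nu\|\nabla\sigma\|_3^3\le C\epsilon$.

(3) Lemma~\ref{IR}, with $\theta\to0$ slowly, gives the inequality ``$\le$'' both for $Q$ and for $\Pi-Q$. The two left-hand sides add up to $\beta\,\nu\|\nabla\sigma\|^2\to n-1$. The two right-hand sides add up to $\nu(\tr\Pi P^\sigma)+o(1)$. This also tends to $n-1$, because the trace of $P_e^\sigma$ is $n-1+\frac14|\nabla_e\sigma|^2$ and each component of $\Pi$ has rank $M^2-1$. So both inequalities are asymptotically equalities.
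\end{proof}

We now remove the coupling to first order. Fix $\delta\in(0,1)$, put $G=(\nabla^*\nabla+\delta)^{-1}$, and define
\[
\varphi=\tfrac12\,G\,\nabla^*\nabla_*\tau .
\]
This is a field on the even sublattice that depends only on $\tau$. It satisfies $|\varphi_x|\le C_\delta$ and $\|\varphi\|_q\le C_\delta\|\nabla\tau\|_q$, and
\begin{equation}\label{Vphi}
V=\beta\langle\nabla\sigma,\nabla\varphi\rangle+\beta\delta\langle\sigma,\varphi\rangle .
\end{equation}
Let $\Phi$ be the map that fixes $\tau$ and replaces $\sigma_x$ by
\[
\sigma'_x=\frac{\sigma_x+\gamma\varphi_x}{|\sigma_x+\gamma\varphi_x|}.
\]
For small $\gamma$, it is a diffeomorphism that commutes with translations and moves each spin by at most $C_\delta\gamma$. Let $c_0=\frac12\int\hat k_1^2\hat k_2^2\,|\hat k|^{-4}>0$.

\begin{lemma}\label{transport}
There is a function $\omega$, with $\omega(\delta)\to0$ as $\delta\downarrow0$, such that the following holds. If $I(\nu)\to0$ or $I(\Phi\nu)\to0$, then, far enough along the sequence,
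\[
\Bigl|\cW(\Phi\nu)+I(\nu)-c_0\gamma^2\bigl[n-2+\nu\bigl((\sigma\cdot\tau)^2\bigr)\bigr]\Bigr|\le\omega(\delta)\bigl(\gamma^2+I(\nu)\bigr).
\]
\end{lemma}

\begin{proof}
The Jacobian of $\sigma_x\mapsto\sigma_x'$ is $j_x=(1+\gamma\sigma_x\cdot\varphi_x)\,|\sigma_x+\gamma\varphi_x|^{-n}$, and
\begin{equation}\label{Ichange}
I(\Phi\nu)-I(\nu)=\nu\Bigl(\tfrac\beta2\|\nabla\sigma'\|^2-\tfrac\beta2\|\nabla\sigma\|^2-M^{-2}\sum_x\log j_x\Bigr).
\end{equation}
Since $\|\sigma'-\sigma\|\le C_\delta\gamma\|\nabla\tau\|$, the integrand is at most $C_\delta\gamma(1+\beta\|\nabla\sigma'\|^2+\beta\|\nabla\tau\|^2)$ in modulus. By Lemma~\ref{equi}(1), $I(\Phi\nu)\to0$ therefore implies $I(\nu)\to0$. So in both cases Lemma~\ref{equi} applies to $\nu$.

Let $\eta_x=\varphi_x-(\sigma_x\cdot\varphi_x)\sigma_x$. For an edge $e=(x,y)$ we have
\begin{gather*}
\sigma'_x=\sigma_x+\gamma\eta_x+O(\gamma^2|\varphi_x|^2),\qquad
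\log j_x=-(n-1)\gamma\,\sigma_x\cdot\varphi_x+O(\gamma^2|\varphi_x|^2),\\
\nabla_e\eta=P_e^\sigma\nabla_e\varphi+O\bigl(|\nabla_e\sigma|(|\varphi_x|+|\varphi_y|)\bigr).
\end{gather*}
Substitute these expansions into \eqref{Vphi} and \eqref{Ichange}, and use $(P_e^\sigma)^2=P_e^\sigma+O(|\nabla_e\sigma|^2)$. We obtain
\begin{equation}\label{expand}
\cW(\Phi\nu)+I(\nu)=\gamma\,\nu(R)+\gamma^2\beta\,\nu\Bigl(\tfrac12\langle\nabla\varphi,P^\sigma\nabla\varphi\rangle+\delta\langle\eta,\varphi\rangle\Bigr)+o(\gamma^2),
\end{equation}
where
\[
R=V-\beta\langle\nabla\sigma,\nabla\eta\rangle-(n-1)\langle\sigma,\varphi\rangle .
\]
Indeed, the remainder is at most $C_\delta\gamma^2\,\nu(\beta\|\nabla\sigma\|_3^3+\beta\|\nabla\tau\|_3^3+\|\nabla\tau\|^2)$, which is $o(\gamma^2)$ by Lemma~\ref{equi}.

\emph{The first-order term.} Let $\varepsilon_x=\sigma_x\cdot(\nabla^*\nabla\sigma)_x=\frac12\sum_{y\sim x}|\sigma_x-\sigma_y|^2$. By \eqref{Vphi} and the definition of $\eta$,
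\[
R=\beta\bigl\langle\varphi,(\delta+\varepsilon-\tfrac{n-1}\beta)\sigma\bigr\rangle=\beta\langle\nabla_*\tau,g\rangle,
\qquad g=\tfrac12\nabla G\bigl[(\delta+\varepsilon-\tfrac{n-1}\beta)\sigma\bigr].
\]
The field $g$ depends only on $\sigma$. By Lemma~\ref{equi}(3),
\[
\limsup\beta\,\nu\|\delta\nabla G\sigma\|^2\le C\int\frac{\delta^2}{(|\hat k|^2+\delta)^2}\le C\delta .
\]
The other two parts of $g$ contribute at most $C_\delta(\beta\,\nu\|\nabla\sigma\|_3^3+\beta^{-1})\to0$ to $\beta\,\nu\|g\|^2$. So eventually $\beta\,\nu\|g\|^2\le C\delta$. Now apply \eqref{master} to $\tau$, with the constant maps $w_{e^*}=\pm\gamma\delta^{-1/2}g_e$. This gives
\[
\gamma\,|\nu(R)|\le\sqrt\delta\,\bigl(I(\nu)+C\gamma^2\bigr).
\]

\emph{The second-order terms.} The symbol of $\frac12\nabla^*\nabla_*$ has modulus $|\hat k_1\hat k_2|$. Hence Lemma~\ref{equi}(3) gives
\[
\limsup\beta\delta\,\nu\|\varphi\|^2\le C\int\frac{\delta}{|\hat k|^2+\delta}\le C\delta\log\frac2\delta ,
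\]
which bounds the term with $\langle\eta,\varphi\rangle$. Next write $\nabla\varphi=E\nabla\tau$, where $E=E\Pi$ is a convolution operator of norm at most $\frac12$ that acts on each component separately. Lemma~\ref{equi}(3), applied to $\tau$ with $Q=E^*P^\sigma E$, gives
\[
\beta\,\nu\langle\nabla\varphi,P^\sigma\nabla\varphi\rangle=M^{-2}\sum_{e,e'}E_{ee'}^2\;\nu\bigl(\Tr P_e^\sigma P_{e'}^\tau\bigr)+o(1).
\]
For fixed $\delta$ the symbol of $E$ is Lipschitz. Pairs $e,e'$ at a large distance therefore contribute little, uniformly in $M$. For pairs at a bounded distance, Lemma~\ref{equi}(1) gives
\[
\nu(\Tr P_e^\sigma P^\tau_{e'})=n-2+\nu\bigl((\sigma\cdot\tau)^2\bigr)+o(1).
\]
Finally, $M^{-2}\sum E_{ee'}^2$ converges to $\int\hat k_1^2\hat k_2^2(|\hat k|^2+\delta)^{-2}$, which tends to $2c_0$ as $\delta\downarrow0$. Inserting these estimates into \eqref{expand} proves the lemma.
\end{proof}

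\begin{proof}[Proof of Theorem~\ref{select}]
By \eqref{apriori} we have $I(\tilde\nu)\le C\gamma^2$. In particular,
\begin{equation}\label{Ikappa}
I(\tilde\nu)/(\beta\kappa^2)\le C\beta^{-1/2}\to0 .
\end{equation}

\emph{Step 1: the sublattices decorrelate.} Let $q$ be one of the fields $\sigma^i$ or $\sigma^i\sigma^j$. Then $\nabla_eq=w(\bar\sigma_e)\cdot\nabla_e\sigma$ for a constant or linear map $w$. Let $q'$ be a field on the even sublattice that depends only on $\tau$ and satisfies $|q'|\le1$. Apply \eqref{master} with $w_e=h_ew$, where $h=\pm\theta\,\nabla(q')^\kappa$. We have
\[
\langle h,\nabla q\rangle=\pm\theta\kappa^2\langle q',q-q^\kappa\rangle,\qquad\|h\|^2\le\theta^2\kappa^2 .
\]
Hence $|\tilde\nu\langle q',q-q^\kappa\rangle|\le C\theta+I(\tilde\nu)/(\theta\beta\kappa^2)$ for every $\theta>0$. By \eqref{Ikappa} the left-hand side tends to zero. Taking for $q'$ the corresponding monomial in the neighboring spin $\tau$, we conclude that
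\[
\tilde\nu(\sigma\cdot\tau)\to a\cdot b,\qquad\tilde\nu\bigl((\sigma\cdot\tau)^2\bigr)\to\Tr\Sigma_\sigma\Sigma_\tau .
\]

\emph{Step 2: the second moments agree.} Fix $\delta$ with $\omega(\delta)\le\frac12$, and let $\nu=\Phi^{-1}\tilde\nu$. Since $\Phi$ moves the spins by $o(1)$, the moments just computed have the same limits under $\nu$. Lemma~\ref{transport} and the bound $\cW(\tilde\nu)\ge-o(\gamma^2)$ give $I(\nu)\le C\gamma^2$. They then give
\[
\max\cW\le-I(\nu)+\gamma^2\bigl[c_0(n-2+\Tr\Sigma_\sigma\Sigma_\tau)+C\omega(\delta)+o(1)\bigr].
\]
Let $\nu_1$ be the measure under which the two sublattices are independent and each carries the $\nu$-law of $\sigma$. Define $\nu_2$ in the same way from the $\nu$-law of $\tau$. Since $\mu$ is a product measure, $\frac12I(\nu_1)+\frac12I(\nu_2)\le I(\nu)$. Averaging the conclusions of Lemma~\ref{transport} for $\nu_1$ and $\nu_2$, we get
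\[
\max\cW\ge-I(\nu)+\gamma^2\bigl[c_0(n-2+\tfrac12\Tr\Sigma_\sigma^2+\tfrac12\Tr\Sigma_\tau^2)-C\omega(\delta)-o(1)\bigr].
\]
Comparing the two bounds yields $\Tr(\Sigma_\sigma-\Sigma_\tau)^2\le C\omega(\delta)$. As $\delta$ is arbitrary, $\Sigma_\sigma=\Sigma_\tau=:\Sigma$.

\emph{Step 3: the covariances are small.} For a unit vector $v\in\R^n$, apply Lemma~\ref{IR} with
\[
Q=\kappa^2\,\nabla(\nabla^*\nabla+\kappa^2)^{-2}\nabla^*\otimes vv^T .
\]
Then $\langle\nabla\sigma,Q\nabla\sigma\rangle=\kappa^2\|v\cdot(\sigma-\sigma^\kappa)\|^2$. Since $M\ge1/\kappa$,
\[
\frac{\tr Q}{\beta\kappa^2}=\frac1{\beta M^2}\sum_k\frac{|\hat k|^2}{(|\hat k|^2+\kappa^2)^2}=\frac1\beta\Bigl(\frac1{2\pi}\log\frac1\kappa+O(1)\Bigr)\to s .
\]
By translation invariance, $\tilde\nu(\tr QP^\sigma)=(1-v\cdot\Sigma v+o(1))\tr Q$. Divide the inequality of Lemma~\ref{IR} by $\beta\kappa^2$, pass to the limit using \eqref{Ikappa}, and let $\theta\downarrow0$. The result is the matrix inequality $\Sigma-aa^T\le s(1-\Sigma)$. The same holds with $b$ in place of $a$.

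\emph{Step 4: conclusion.} The matrix $\Gamma=(1+s)\Sigma-s$ has trace $1-(n-1)s$. By Step~3, $\Gamma\le aa^T$ and $\Gamma\le bb^T$. We may assume that $|a|\le|b|$. If $b=0$, then $\Tr\Gamma\le0$ and we are done. Otherwise, compute the trace in an orthonormal basis that contains $b/|b|$. Use the first inequality for this vector and the second for all the others. This gives
\[
1-(n-1)s=\Tr\Gamma\le\frac{(a\cdot b)^2}{|b|^2}\le|a\cdot b| .\qedhere
\]
\end{proof}

\section{Proof of phase coexistence}\label{sec4}

\subsection{Chessboard estimates}
Let $B$ be a multiple of four, let $\Lambda=\{0,\dots,B\}^2$, and let $L$ be a multiple of $2B$. A \emph{block event} is an event that depends on the spins in $\Lambda$ and is invariant under the reflections in the two midlines of $\Lambda$. These reflections preserve both sublattices, as well as the sign in the definition of $u$. For a block event $\cA$, put
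\[
\fz_L(\cA)=\PP_L\bigl(\text{all translates of $\cA$ by $B\Z^2$ occur}\bigr)^{(B/L)^2},\qquad\fz(\cA)=\limsup_{L\to\infty}\fz_L(\cA).
\]
The interaction is a sum over plaquettes, so $\PP_L$ is reflection positive with respect to horizontal and vertical lines of sites. This has two standard consequences; see \cite{FILS} and \cite[Section~4.1]{BCK}.
\begin{enumerate}
\item[(1)] The probability that $m$ given distinct translates of $\cA$ by $B\Z^2$ all occur is at most $\fz_L(\cA)^m$.
\item[(2)] If $\cA$ is covered by finitely many block events $\cA_i$, then $\fz(\cA)\le\sum_i\fz(\cA_i)$.
\end{enumerate}

We also need to pass from $\T_L$ to $\D_M$. Let $M$ be a multiple of $B$, and represent $\D_M$ by a diamond with $2M^2$ sites. Let $\PP^\D$ be the Gibbs measure on $\D_M$. Let $\cA^\D$ be the event that $\cA$ occurs in every translate of $\Lambda$ by $B\Z^2$ that lies inside the diamond. As $L\to\infty$, all but a vanishing fraction of $\T_L$ can be tiled by translates of the diamond by its periods. Changing the bonds along the boundary of one diamond changes the Boltzmann weight by a factor of at most $e^{C\beta M}$. Hence, for $\beta\ge1$,
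\begin{equation}\label{change}
\log\fz(\cA)\le\frac{B^2}{2M^2}\log\PP^\D(\cA^\D)+\frac{C\beta B^2}M .
\end{equation}

\subsection{Good and bad events}
Fix $\epsilon\in(0,\frac12)$ and put
\[
\rho=1-\frac{n-1}{2\pi\beta}\log\frac2\gamma .
\]
For $\gamma>0$, we consider only parameters with $\rho\ge2\epsilon$.

Let $m_\sigma$ and $m_\tau$ be the averages of $\sigma$ and $\tau$ over $\Lambda$. Let $m_\sigma^i$ and $m_\tau^i$, $i=1,\dots,4$, be their averages over the four closed quadrants of $\Lambda$. To each plaquette assign the mean of $u_r\cdot u_{r'}$ over its four sides, and let $N$ be the average of this quantity over the plaquettes of $\Lambda$.

\begin{definition}
The block $\Lambda$ is \emph{good of type $\pm$} if $\pm N\ge\rho-\epsilon$ and $\pm\,m^i_\sigma\cdot m_\tau^i>0$ for $i=1,\dots,4$. Otherwise it is \emph{bad}. The event that $\Lambda$ is bad is denoted by $\cB$.
\end{definition}

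We estimate $\fz(\cB)$ separately in two regimes.

\begin{lemma}\label{fixed}
Let $\beta\to\infty$ and $B=4\lceil\log\beta\rceil$. If $\gamma_0\le\gamma\le2-\beta^{-1/4}$ for some fixed $\gamma_0>0$, then $\fz(\cB)\to0$. Moreover, \eqref{p0} holds.
\end{lemma}

\begin{proof}
For the moment allow any $\gamma\in[0,2-\beta^{-1/4}]$. Let $\cB_{\rm E}$ be the event that $|\nabla u|>\Delta/(4B)$ on some diagonal in $\Lambda$. All terms in \eqref{Hgrad} are nonnegative, and $p\ge-C\log\beta$ by Lemma~\ref{harm}. Hence
\[
\fz(\cB_{\rm E})\le\exp\bigl\{CB^2\log\beta-c(2-\gamma)\beta\Delta^2B^{-2}\bigr\}\to0,
\]
because $(2-\gamma)\beta\Delta^2\ge\beta^{1/20}$.

Let $\cA_{a,b}$ be the event that $|\sigma-a|\le\Delta$ and $|\tau-b|\le\Delta$ throughout $\Lambda$. Any two sites of one sublattice of $\Lambda$ are joined by at most $2B$ diagonals. So the complement of $\cB_{\rm E}$ is covered by the events $\cA_{a,b}$ with $a,b$ in a $\Delta/2$-net of the sphere. There are at most $\beta^C$ such events. By Lemma~\ref{harm},
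\begin{equation}\label{zab}
\fz(\cA_{a,b})\le\exp\bigl\{B^2\bigl(f(a\cdot b)-p(\beta,\gamma)+o(1)\bigr)\bigr\}.
\end{equation}

If $\gamma=0$, then $f$ is constant. Applying subadditivity to the sure event gives $\frac12\le\beta^C\exp\{B^2(f-p+o(1))\}$. Since $B^2/\log\beta\to\infty$, this yields $p\le f+o(1)$ and proves \eqref{p0}.

Now let $\gamma\ge\gamma_0$. If $|a\cdot b|>1-\epsilon/2$ and $\beta$ is large, then $\cA_{a,b}$ is disjoint from $\cB$. For the remaining pairs, $f(1)-f(a\cdot b)=F(\gamma\,a\cdot b)-F(\gamma)$ is bounded below by a positive constant that depends only on $\gamma_0$ and $\epsilon$. By \eqref{zab} and the bound $p\ge f(1)-o(1)$, the sum of their weights tends to zero.
\end{proof}

\begin{lemma}\label{weak}
Let $\beta\to\infty$, $\gamma\to0$ and $B=4\lceil\beta^{1/8}/\gamma\rceil$. Then $\fz(\cB)\to0$.
\end{lemma}

\begin{proof}
It suffices to find, in any such sequence, a subsequence along which the claim holds. We may therefore assume \eqref{seq}, with $M$ a multiple of $B$. Then $\rho\to1-(n-1)s$, the quantity $\gamma^2B^2$ is of order $\beta^{1/4}$, and the last term in \eqref{change} tends to zero. Define the block events
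\begin{align*}
\cB_1&=\bigl\{|m^i_\sigma-m_\sigma|>\epsilon/8\text{ or }|m^i_\tau-m_\tau|>\epsilon/8\text{ for some }i\bigr\},\\
\cB_2&=\bigl\{|N|\le\rho-\epsilon\text{ or }|N-m_\sigma\cdot m_\tau|\ge\epsilon/2\bigr\}.
\end{align*}
If neither occurs, then $|m_\sigma^i\cdot m_\tau^i-N|<\epsilon\le|N|$ for all $i$, and the block is good. Thus $\cB\subset\cB_1\cup\cB_2$.

\emph{The event $\cB_1$.} On $\cB_1$, one of $16n$ linear functionals exceeds $c\epsilon$. Each of them is, up to sign, a component of some $m^i_\sigma-m_\sigma$ or $m^i_\tau-m_\tau$. By the discrete Poincar\'e inequality, each can be written as $\sum h_e\cdot\nabla_eu$, where the sum is over the diagonals in $\Lambda$ and $\sum|h_e|^2\le C$. Distinct translates of $\Lambda$ by $B\Z^2$ share no diagonals. Let $K\ge M^2/B^2$ be the number of these translates in the diamond. Lemma~\ref{GD} for constant maps, the exponential Chebyshev inequality and a union bound give
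\[
\mu(\cB_1^\D)\le\bigl(16n\,e^{-c\beta\epsilon^2}\bigr)^K .
\]
By Jensen's inequality $\mu(e^{\gamma M^2V})\ge1$. Hence the Cauchy--Schwarz inequality and \eqref{rough} give $\PP^\D(\cB_1^\D)\le e^{C\gamma^2M^2}\mu(\cB_1^\D)^{1/2}$. By \eqref{change},
\[
\log\fz(\cB_1)\le C\gamma^2B^2+C-c\beta\epsilon^2\to-\infty .
\]

\emph{The event $\cB_2$.} Suppose that $\fz(\cB_2)$ stays bounded away from zero along a subsequence. Consider the vector formed by $m_\sigma$, $m_\tau$, $N$ and the averages of $\sigma\sigma^T$ and $\tau\tau^T$ over $\Lambda$. Divide its range into at most $\beta^C$ cells of diameter $1/\beta$. By subadditivity, there is a cell such that the part $\cA$ of $\cB_2$ on which the vector lies in this cell satisfies
\[
\log\fz(\cA)\ge-C\log\beta=-o(\gamma^2B^2).
\]
Along a further subsequence, these cells converge to a point $(a,b,N_\infty,\Sigma_\sigma,\Sigma_\tau)$.

By \eqref{change}, the measure $\PP^\D(\,\cdot\,|\,\cA^\D)$ satisfies
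\[
\cW=\max\cW+M^{-2}\log\PP^\D(\cA^\D)\ge\max\cW-o(\gamma^2).
\]
Let $\tilde\nu$ be its average over the translations that preserve the sublattices. Since $\cW$ is concave, $\tilde\nu$ obeys the same lower bound.

We check the remaining hypothesis of Theorem~\ref{select}. Let $\bar\sigma$ now denote the moving average of $\sigma$ over squares of side $B'=\lceil\beta^{3/16}/\gamma\rceil$. Since $B\ll B'\ll M$, we have $\tilde\nu\|\bar\sigma-a\|^2\to0$. The symbol of the moving average differs from one by at most $CB'|\hat k|$. Hence $\|\sigma^\kappa-\bar\sigma^\kappa\|\le C\kappa B'\to0$. Smoothing is a contraction that fixes constants, so $\sigma^\kappa\to a$ in mean square. The same argument applies to $\tau$, $\sigma\sigma^T$ and $\tau\tau^T$.

By \eqref{apriori} and Lemma~\ref{equi}(1), the mean of $u_r\cdot u_{r'}$ under $\tilde\nu$ is the same, up to $o(1)$, for all pairs of nearest neighbors. So $\tilde\nu(\sigma\cdot\tau)\to N_\infty$. Theorem~\ref{select} now gives $N_\infty=a\cdot b$ and $|N_\infty|\ge1-(n-1)s$. This contradicts $\cA\subset\cB_2$.
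\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We prove \eqref{mainbd} with $2\epsilon$ in place of $\epsilon$. There is nothing to prove if $\rho<2\epsilon$. If the claim fails for every $\beta_0$, there is a sequence of counterexamples with $\beta\to\infty$. Along a subsequence, $\gamma$ either tends to zero or stays bounded away from zero. By Lemmas~\ref{fixed} and~\ref{weak}, we can then choose $B$ and numbers $\eta\to0$ with $\fz(\cB)<\eta$.

Consider the overlapping blocks $\Lambda_t=\Lambda+\frac B2t$, $t\in\Z^2$, with block averages $N_t$. Blocks with neighboring indices share a quadrant. If both are good, they therefore have the same type. Fix $t$ and $t'$, and let $\mathcal C$ be the event that $\Lambda_t$ and $\Lambda_{t'}$ are not both good and of the same type.

Take a square $\mathcal V\subset\Z^2$ that contains $t$ and $t'$. On $\mathcal C$ there is a $*$-connected set of indices of bad blocks in $\mathcal V$ that meets every path from $t$ to $t'$ in $\mathcal V$. If such a set has $m$ elements, it comes within distance $Cm$ of $t$ or $t'$. Hence there are at most $C^m$ candidates of size $m$.

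Any set of indices has at least a quarter of its elements in one class modulo $2\Z^2$, and the chessboard estimate applies to the blocks of one class. Put
\[
q=\sum_{m\ge1}C^m\eta^{m/4},
\]
so that $q\to0$. Place $K$ disjoint translates of $\mathcal V$ in the torus, with $K$ of order $L^2$ as $L\to\infty$. For large $L$, any $k$ of the corresponding translates of $\mathcal C$ occur together with probability at most $q^k$. So the number $\mathcal N$ of those that occur satisfies $\PP_L(q^{-\mathcal N})\le2^K$.

Now let $\langle-\rangle$ be a translation-invariant Gibbs state. By the DLR equations, its marginal on an $L\times L$ box has density at most $e^{C\beta L}$ with respect to $\PP_L$. Jensen's inequality gives
\[
K\,\langle\mathbf 1_{\mathcal C}\rangle\log(1/q)\le K\log2+C\beta L .
\]
Letting $L\to\infty$, we obtain $\langle\mathbf 1_{\mathcal C}\rangle\le\log2/\log(1/q)$, uniformly in $t$ and $t'$. Consequently,
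\[
\langle N_tN_{t'}\rangle\ge(\rho-\epsilon)^2-\frac{2\log2}{\log(1/q)} .
\]
Average this over $t$ and $t'$ in a large square. Every plaquette lies in exactly four blocks. If the state is ergodic, the left-hand side therefore converges to $\frac14\langle\fn_r\rangle^2$. Since $q\to0$, we eventually have $\frac12|\langle\fn_r\rangle|\ge\rho-2\epsilon$, which is a contradiction.

Finally, ergodic Gibbs states exist \cite{Georgii}. A $90^\circ$ rotation of the lattice maps an ergodic Gibbs state to another one and reverses the sign of $\langle\fn_r\rangle$. \qed

\section{Absence of order}\label{sec5}

\subsection{Finite-size estimates}
In this section $n\in\{3,4\}$, and $(A,\xi)$ is a decay bound at $\beta$. We first treat a single sublattice, in its own coordinates. For an $O(n)$ ferromagnet with nonnegative couplings on a finite graph, write $G_{xy}=\langle\sigma_x\cdot\sigma_y\rangle$.

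We use the inequalities of Dunlop \cite{Dunlop} and of Kunz, Pfister and Vuillermot \cite{KPV}. With $E_{xy}=\sigma_x^1\sigma_y^1+\sigma_x^2\sigma_y^2$, they state that for $n=3,4$ and any four sites,
\begin{equation}\label{KPV}
\Cov(E_{xy},E_{uv})\ge0,\qquad\Cov(E_{xy},\,\sigma_u\cdot\sigma_v-E_{uv})\le0 .
\end{equation}
They imply that
\begin{equation}\label{cov}
|\Cov(\sigma_x\cdot\sigma_y,\sigma_u\cdot\sigma_v)|\le G_{xu}G_{yv}+G_{xv}G_{yu}.
\end{equation}
To see this, put $\alpha=\Cov(\sigma_x^1\sigma_y^1,\sigma_u^1\sigma_v^1)$ and $\alpha'=\Cov(\sigma_x^1\sigma_y^1,\sigma_u^2\sigma_v^2)$. By symmetry, \eqref{KPV} says that $0\le-\alpha'\le\alpha$. The left-hand side of \eqref{cov} is $|n\alpha+n(n-1)\alpha'|\le n^2(\alpha-\alpha')$. By $O(n)$ invariance,
\[
\alpha-\alpha'=\langle\sigma_x^1\sigma_u^1\sigma_y^2\sigma_v^2\rangle+\langle\sigma_x^1\sigma_v^1\sigma_y^2\sigma_u^2\rangle .
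\]
Applying the inequality $\alpha'\le0$ to these two pairings gives \eqref{cov}.

\begin{lemma}\label{finite}
For each $\epsilon>0$ there is a $C_0=C_0(\epsilon)$ with the following property. Let $L$ be the least multiple of four that exceeds $C_0\,\xi\log(A\xi(2+\beta))$. Then there is a number $p_*$ such that the partition function of the ferromagnet satisfies
\[
\bigl|\log Z(\T)-|\T|\,p_*\bigr|\le\epsilon
\]
on every quotient $\T$ of $\Z^2$ by two orthogonal periods with lengths in $[L/2,2L]$.
\end{lemma}

\begin{proof}
Let $R=L/100$ and $g_0=Ae^{-R/\xi}$. If $C_0$ is large, then $(1+\beta)^2L^3g_0$ is as small as we wish. For $b\le\beta$, let $g(b)$ be the maximum of $G_{xy}$ over all couplings in $[0,b]$ on $\T$ and all $x,y$ at distance at least $R$.

Given such $x$ and $y$, cut $\T$ open along the boundary of a fundamental rectangle that stays at distance at least $R$ from both points. This removes at most $CL$ bonds and leaves a subgraph of $\Z^2$. We restore the bonds gradually and use \eqref{decay} and \eqref{cov}. The result is
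\[
g(b)\le g_0+C\beta L\,g(b)^2 .
\]
This excludes the value $g(b)=2g_0$. Since $g$ is continuous and $g(0)=0$, it follows that $g(\beta)\le2g_0$.

Now let all couplings equal $b\le\beta$. Fix an edge, and gradually remove the bonds that leave the box of radius $2R$ around it. By \eqref{cov}, the mean energy of the edge differs by at most $C\beta Lg_0^2$ from its value in the free box. The latter value does not depend on $\T$. Summing over the edges and integrating over $b\in[0,\beta]$ proves the claim.
\end{proof}

We return to \eqref{Ham} and add the term $-h\sum_r\fn_r$ to $\beta\mathscr H$. Let $Z(N,N')$ be the partition function on the $N\times N'$ torus, with $N,N'\ge4$ even. Put
\[
\mathsf d(L)=4\log Z(L,L)-\log Z(2L,2L).
\]

\begin{lemma}\label{doubling}
We have $\mathsf d(L)\ge0$. If $\mathsf d(L)\le1/66$, then $\mathsf d(2L)\le33\,\mathsf d(L)^2$.
\end{lemma}

\begin{proof}
Define
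\[
\mathsf a(N,N')=\log\frac{Z(N,N')^2}{Z(2N,N')},\qquad\mathsf b(N,N')=\log\frac{Z(N,N')^2}{Z(N,2N')}.
\]
The transfer operator has a continuous symmetric kernel, so $Z(N,N')=\sum_i\lambda_i^N$ with real $\lambda_i$. Thus $e^{-\mathsf a}=\sum p_i^2$ for the probability vector $p_i=\lambda_i^N/Z(N,N')$, and in particular $\mathsf a\ge0$. The largest entry $p_1$ is at least $e^{-\mathsf a}$, so $\sum_{i>1}p_i^2\le\mathsf a^2$. If $\mathsf a(N,N')\le\frac15$, it follows that
\[
\mathsf a(2N,N')\le2\log\bigl(1+\mathsf a^2/p_1^2\bigr)\le3\,\mathsf a(N,N')^2 .
\]
The same statements hold for $\mathsf b$ in the other direction. Directly from the definitions,
\begin{equation}\label{cocycle}
2\mathsf b(N,N')+\mathsf a(N,2N')=2\mathsf a(N,N')+\mathsf b(2N,N'),
\end{equation}
and both sides equal $\mathsf d=\mathsf d(L)$ when $N=N'=L$.

Hence $\mathsf d\ge0$, and $\mathsf a(L,2L)$ and $\mathsf b(2L,L)$ are at most $\mathsf d$. This gives $\mathsf b(2L,2L)\le3\mathsf d^2$. Identity \eqref{cocycle} at $(L,2L)$ then gives $\mathsf a(L,4L)\le2\mathsf d+3\mathsf d^2\le3\mathsf d$, and so $\mathsf a(2L,4L)\le27\mathsf d^2$. Finally, $\mathsf d(2L)=2\mathsf b(2L,2L)+\mathsf a(2L,4L)\le33\mathsf d^2$.
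\end{proof}

\subsection{Proofs of Theorem~\ref{converse} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{converse}]
Let $\epsilon$ be a small absolute constant, and let $L$ be as in Lemma~\ref{finite}. Each sublattice of $\T_L$ is a torus with periods $(\ell,\pm\ell)$, where $\ell=L/2$. Lemma~\ref{finite} applies to this torus and to its double. Hence $\mathsf d(L)\le10\epsilon$ when $\gamma=h=0$.

To switch on $\gamma$ we need Gaussian domination on this tilted torus. It consists of $\ell$ rings of length $2\ell$, closed up with a half-turn $\Theta$. In terms of the functions $\psi_z$ from the proof of Lemma~\ref{GD}, the ring-to-ring transfer operator has the form $W^*W$, with $W$ a Hilbert--Schmidt operator. Let $k$ be a field on the edges between the rings. Replacing $\nabla_e\sigma$ by $\nabla_e\sigma-k_e$ replaces the $i$th transfer operator by $W^*U_iW$, where $U_i$ is a unitary translation. H\"older's inequality for Schatten norms gives
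\[
\Tr\bigl(W^*U_1W\cdots W^*U_\ell W\,\Theta\bigr)\le\Tr\,(W^*W)^\ell .
\]
The right-hand side is the partition function of the untwisted $\ell\times2\ell$ torus. By Lemma~\ref{finite}, it is at most $e^{2\epsilon}$ times that of the tilted torus. The same argument applies to the edges in the other direction. By the Cauchy--Schwarz inequality, every edge field $k$ then satisfies
\[
\bigl\langle e^{\beta\sum k_e\cdot\nabla_e\sigma}\bigr\rangle_{\gamma=0}\le e^{2\epsilon}\,e^{\beta\sum|k_e|^2}.
\]
Applying this twice, as in \eqref{rough}, and using Jensen's inequality for the lower bound, we get
\[
0\le\log\frac{Z_L(\gamma)}{Z_L(0)}\le4\epsilon+C\gamma^2L^2 .
\]
The lower bound also holds on $\T_{2L}$. Therefore
\[
\mathsf d(L)\le26\epsilon+C\gamma^2L^2+C|h|L^2 .
\]
If $\epsilon$ and the constant $c$ in the theorem are small enough, this is at most $1/66$ for all $h$ in a neighborhood of zero.

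Let $L_j=2^jL$. Lemma~\ref{doubling} gives $0\le\mathsf d(L_j)\le2^{-2^j}$. By telescoping, the pressure $p(h)$ differs from $L_j^{-2}\log Z(L_j,L_j)$ by at most $2^{-2^j}$. The latter function has second derivative at most $4L_j^2$ in $h$. Choosing $2^j$ to be the least power of two above $2\log_2(1/|h|)$, we obtain
\[
p(h)+p(-h)-2p(0)=O\bigl(h^2\log^2|h|\bigr),\qquad h\to0 .
\]
The function $p$ is convex, and it is even by the $90^\circ$ rotation symmetry. So it is differentiable at zero, with $p'(0)=0$. In every translation-invariant Gibbs state, $\langle\fn_r\rangle$ is a subgradient of $p$ at zero \cite[Chapter~16]{Georgii}. Hence $\langle\fn_r\rangle=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (1) follows from Theorem~\ref{main}. A decay bound at $b$ is also a decay bound at all smaller values. For fixed $b$, statement (a) and Theorem~\ref{converse} therefore give $\beta_-\ge b$ once $\gamma$ is small, which proves (2). For (3), fix $\epsilon\in(0,1)$ and take $b=(1-\epsilon)\pi^{-1}\log(1/\gamma)$. By (b), we may take $\xi=\gamma^{-1+\epsilon+o(1)}$. Theorem~\ref{converse} then gives $\beta_-\ge b$ for small $\gamma$.
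\end{proof}

\end{document}
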